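# The cones of cycles of the moduli space of stable rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge 2$ and $d\ge 1$. For $n$ large we determine all $d$-dimensional rational linear sections of the cone of effective $k$-cycles of $\overline M_{0,n}$, and of its cone of nef classes of codimension $k$. They are exactly the pointed cones with a recursively enumerable set of integral generators, respectively of integral inequalities.

## 1. Introduction

The result of this paper (Theorem 7.2) describes which convex cones occur inside the Chow ring of $\overline M_{0,n}$. Fix $k\ge2$ and $d\ge1$, and let $n$ be large. A pointed cone in $\mathbb R^d$ is a rational linear section of the cone of effective $k$-cycles *if and only if* it is generated by a recursively enumerable set of integer vectors. It is a rational linear section of the nef cone in codimension $k$ *if and only if* it is cut out by a recursively enumerable set of integral linear inequalities. In particular, effectivity and nefness are undecidable on a single space $\overline M_{0,n}$. Also, the effective and nef cones of every smooth projective variety, in every dimension and characteristic, occur as such sections.

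The rings themselves are known. Keel [Ke] presented the Chow ring of $\overline M_{0,n}$. For the stack of all nodal rational curves, the computation begun by Fulghesu [Fu] was completed by Bae and Schmitt [BS]. A presentation does not say which classes are effective, and Fulton asked whether they are just the positive combinations of strata (see [KM]). For divisors, and hence for cycles of dimension at least $2$, Keel and Vermeire [Ve] showed that they are not. For curves this was recently shown by Alexeev [A]. The pseudoeffective cone of divisors is not polyhedral for $n\ge7$ [CLTU, Mu, B], and further extremal cycles of higher codimension were found in [CC, S]. The closest universality statement we know in the literature is that of [CLTU]: every toric variety blown up at a general point is a rational contraction of some $\overline M_{0,n}$. Our theorem says that in dimension $k\ge2$ the sections obey no constraint beyond those valid on every variety.

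The main step rests on the following fact. A numerical condition on a surface in $\overline M_{0,n}$ forces six chosen marked points to be in involution whenever five of them have two moduli. By an algebraic lemma (2.1), enough such conditions force any prescribed polynomial equations. Thus the cones of surfaces of any variety over $\overline{\mathbb Q}$ are sections of those of $\overline M_{0,n}$ (Proposition 4.3). We then realize arbitrary recursively enumerable cones, starting from powers of an elliptic curve (Sections 5 and 6).

Encoding equations by configurations goes back to von Staudt and Mnëv; see [Va]. The idea of marking all points of a projective line over a countable function field, and concluding by compactness, appears in [A], but we use no result of that paper. For cones of cycles on powers of abelian varieties see [DELV].

**Conventions.** Unless stated otherwise, varieties are smooth, connected, projective and defined over $\overline{\mathbb Q}$. Cycles are taken over $\mathbb C$, and a *surface* in a variety is an irreducible closed subset of dimension $2$. We write $N_k(X)$ for the real space of numerical classes of $k$-cycles and $N^k(X)$ for its dual. The cone generated by subvarieties is $\operatorname{Eff}_k(X)$, and $\operatorname{Nef}^k(X)$ is its dual cone. For $H$ ample, $H^k$ is positive on $\overline{\operatorname{Eff}}_k(X)\setminus\{0\}$ [FL], so on this cone it is comparable to any norm.

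A *section* of a cone is its preimage under an injective linear map defined over $\mathbb Q$. A cone is *pointed* if its closure contains no line. In that case, for any norm, there is a rational linear form $\lambda$ with $\lambda\ge\|\cdot\|$ on the cone. We abbreviate "recursively enumerable" to r.e.

## 2. Algebraic lemmas

We collect four lemmas that involve no moduli. For distinct points $a,a',b,b'$ of a projective line, let $\sigma_{aa',bb'}$ be the projective involution exchanging $a$ with $a'$ and $b$ with $b'$.

Let $L$ be a field, and suppose that certain quintuples of distinct points of $\mathbb P^1(L)$ are declared *free*. Call $g,h\in L^*$ *independent* if $(0,\infty,1,g,h)$ is free. We assume:

- (F1) freeness is invariant under permutations and under $PGL_2(L)$;
- (F2) for $g\in L^*$, the set $N(g)$ of elements of $L^*$ not independent of $g$ is a subgroup;
- (F3) if $g,h$ are independent, then $(\infty,1,g,h,gh)$ is free.

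Note that $g\in N(g)$.

**Lemma 2.1.** *Let $K$ be a field and $f:\mathbb P^1(K)\to\mathbb P^1(L)$ a map fixing $0,1,\infty$, with $f(u),f(w)$ independent for some $u,w$. Suppose that*
$$f\big(\sigma_{aa',bb'}(c)\big)=\sigma_{f(a)f(a'),f(b)f(b')}\big(f(c)\big)\tag{1}$$
*whenever $(a,a',b,b',c)$ has free image. Then every multihomogeneous polynomial with integer coefficients that vanishes at $(x_1,\dots,x_r)\in\mathbb P^1(K)^r$ also vanishes at $(f(x_1),\dots,f(x_r))$.*

**Proof.** Put $U=f^{-1}(L^*)\subset K^*$. We first show that
$$f(bx/c)=f(b)f(x)/f(c)\qquad\text{for } b,c,x\in U.\tag{2}$$
Set $\mu=f(b)/f(c)$. Applied to $(0,\infty,b,x,c)$, formula (1) gives (2) whenever $f(x)\notin f(c)N(\mu)$.

Call $\mu\in L^*$ *central* if $f(U)\subset N(\mu)$. The central elements form the subgroup $\bigcap_{x\in U}N(f(x))$, which does not contain $f(u)$.

Suppose $\mu$ is not central. Since $1\in f(U)$, there is $x_0\in U$ with $f(x_0)\notin f(c)N(\mu)$. Then $f(bx_0/c)=\mu f(x_0)$. Replacing $(b,c)$ by $(bx_0/c,x_0)$, we obtain (2) whenever $f(x)\notin f(x_0)N(\mu)$. The two excluded cosets are disjoint, so (2) holds for all $x$.

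Suppose $\mu$ is central. Choose $e\in\{1,u\}$ with $f(e)/f(c)$ not central. Then $f(b)/f(e)$ is not central either, and we apply the previous case to the two factors of $b/c=(b/e)(e/c)$. This proves (2). Hence $U$ is a group and $f|_U$ is a homomorphism.

Next let $\beta,\gamma\in U$ have independent images. We claim that
$$f(\beta\gamma/x)=f(\beta\gamma)/f(x)\qquad\text{for all }x\in\mathbb P^1(K).\tag{3}$$
For $x\in U$ this is (2). If $f(x)=\infty$, then $(1,\beta\gamma,\beta,\gamma,x)$ has free image by (F3). The same holds if $f(x)=0$, as one sees by applying $z\mapsto f(\beta\gamma)/z$. In both cases (1) gives (3).

The pair $(\beta\gamma,\gamma)$ also has independent images, by (F2). Comparing (3) for the two pairs gives $f(\gamma x)=f(\gamma)f(x)$ for all $x$. This applies to every $\gamma\in U$ whose image is not central, and these elements generate $U$. Therefore
$$f(gx)=f(g)f(x),\qquad f(1/x)=1/f(x)\qquad (g\in U,\ x\in\mathbb P^1(K)).$$
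The hypotheses are unchanged when $f$ is conjugated by $z\mapsto z/(z-1)$. For the conjugate map, the second identity says that $f(1-x)=1-f(x)$. Consequently $f(g-x)=f(g)-f(x)$ for $g\in U$.

Let $O=f^{-1}(L)$ and $x,y\in O$. Choose $g\in\{1,u,w\}$ with $f(g)\ne f(x),f(y)$, so that $g-x$ and $g-y$ lie in $U$. The identities
$$x-y=(g-y)-(g-x),\qquad xy=gy-(g-x)y$$
show that $O$ is a ring and that $f:O\to L$ is a homomorphism. If $x\notin O$, then $f(1/x)=0$. So every $x\in\mathbb P^1(K)$ has homogeneous coordinates in $O$ whose images are homogeneous coordinates of $f(x)$. The lemma follows. ∎

The next two lemmas use the theorem of Davis, Putnam, Robinson and Matiyasevich [D]: *every r.e. subset of $\mathbb Z^d$ is the projection of the set of integer zeros of a polynomial with integer coefficients.*

**Lemma 2.2.** *Let $S\subset\mathbb N^d\setminus\{0\}$ be r.e. There are integral quadratic forms $q_1,\dots,q_t$ in finitely many variables $v=(v_0,v_1,\dots,v_d,\dots)$ with the following properties, where $\ell=v_1+\dots+v_d$.*

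1. *No nonzero rational common zero has $v_0=0$.*
2. *Every common zero satisfies $|v|^2=31\ell^2$.*
3. *As $v$ runs over the integer common zeros with $v_0=1$, the vectors $\ell\cdot(v_1,\dots,v_d)$ are nonzero and span exactly the rays spanned by the elements of $S$.*

**Proof.** After introducing unknowns for products, membership $s\in S$ is equivalent to the solvability in integers $a_1,a_2,\dots$ of a system of equations of degree at most $2$ in $(s,a)$. Take as variables
$$v=(v_0,v_1,\dots,v_d,\ s,\ a,\ m,\ c_1,c_2,c_3,\ g_1,\dots,g_4).$$
Homogenize the system to degree $2$ using $v_0$, and add the equations
$$v_0v_i=ms_i\ \ (1\le i\le d),\qquad 28\ell^2+v_0^2=c_1^2+c_2^2+c_3^2,\qquad |v|^2=31\ell^2 .$$
The number $28$ is not a sum of three rational squares. So a rational zero with $v_0=0$ has $\ell=0$, and hence $v=0$. An integer zero with $v_0=1$ has $\ell\neq0$ and $(v_1,\dots,v_d)=ms$ with $s\in S$. Thus $\ell\cdot(v_1,\dots,v_d)$ is a positive multiple of $s$.

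Conversely, fix $s\in S$ and a solution $a$, put $v_0=1$, and take $m$ large. The $c_i$ exist by the three squares theorem, because $28\ell^2+1\equiv1\pmod 4$. The squares of the variables other than the $g_i$ add up to at most $30\ell^2$ plus a constant. The $g_i$ then exist by the four squares theorem. ∎

Let $\mathcal P_N$ be the span of the polynomials $1,b_j,b_j^2$ for $1\le j\le N$. Let $\mathcal Q_I$ be the space of real quadratic forms on $\mathbb R^I$.

**Lemma 2.3.** *Let $S\subset\mathbb Z^d$ be r.e., and assume that $S^\vee=\{y\in\mathbb R^d: s\cdot y\ge0\text{ for all }s\in S\}$ is pointed. There are a finite set $I$, an integer $N$ and a rational linear map $y\mapsto F_y\in\mathcal Q_I\otimes\mathcal P_N$ such that:*

1. *if $y\in S^\vee$, then $F_y\ge0$ on $\mathbb R^I\times\mathbb Z^N$;*
2. *for each $s\in S$ there are a primitive $v\in\mathbb Z^I$ and $b\in\mathbb Z^N$ with $F_y(v,b)=s\cdot y$ for all $y$.*

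**Proof.** Write $S$ as the projection, to the first $d$ coordinates, of the integer zeros of a polynomial $P=\sum p_\alpha b^\alpha$ of degree at most $D$, where $D\ge1$. Put $t=(1+|b|^2)^{1/2}$ and expand $t^{2D}=\sum r_\alpha b^\alpha$. The coordinates of $v$ will be $w_\alpha$ for $|\alpha|\le D$ and $z_\alpha$ for $|\alpha|\le2D$. Let $\Theta(v,b)$ be the sum of the squares of all the expressions
$$w_{\alpha+e_j}-b_jw_\alpha,\qquad z_{\alpha+e_j}-b_jz_\alpha,\qquad \sum p_\alpha w_\alpha,\qquad w_0-\sum r_\alpha z_\alpha .$$
Each involves at most one $b_j$, so $\Theta\in\mathcal Q_I\otimes\mathcal P_N$.

Put $\varepsilon=\Theta^{1/2}$. By induction on $|\alpha|$ we have $w_\alpha=b^\alpha w_0+O(\varepsilon t^{|\alpha|-1})$, and likewise for $z_\alpha$. The implied constants do not depend on $(v,b)$. Hence
$$P(b)w_0=O(\varepsilon t^{D-1}),\qquad t^{2D}z_0=w_0+O(\varepsilon t^{2D-1}).$$
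If $b$ is integral and $P(b)\ne0$, it follows that $z_0=O(\varepsilon/t)$. Thus $z_0^2|b|\le C\Theta$ for a fixed integer $C$.

Choose a rational linear form $\lambda$ with $\lambda(y)\ge|y|$ on $S^\vee$, and set
$$F_y=z_0^2\,(y_1b_1+\dots+y_db_d)+C\lambda(y)\Theta .$$
Let $y\in S^\vee$. If $P(b)=0$, both terms are nonnegative. If $P(b)\neq0$, the second dominates the first. This proves the first assertion. For the second, take a zero $b$ of $P$ above $s$, and put $z_\alpha=b^\alpha$ and $w_\alpha=t^{2D}b^\alpha$. ∎

**Lemma 2.4.** *For each $d$ there is an r.e. set $\mathcal U\subset\mathbb Z^{d+3}$ such that $\operatorname{cone}(\mathcal U)$ and $\mathcal U^\vee$ are pointed, and such that for every r.e. set $S\subset\mathbb Z^d$:*

1. *if $\operatorname{cone}(S)$ is pointed, it is a section of $\operatorname{cone}(\mathcal U)$;*
2. *if $S^\vee$ is pointed, it is a section of $\mathcal U^\vee$.*

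**Proof.** Let $(S_e)_{e\in\mathbb N}$ be a standard enumeration of the r.e. subsets of $\mathbb Z^d$, and put
$$\mathcal U=\{(s,\ |s|_1,\ e|s|_1,\ e^2|s|_1)\ :\ e\in\mathbb N,\ s\in S_e\}.$$
This set spans $\mathbb R^{d+3}$. The norm of its elements is bounded by a multiple of the linear function $(1+e^2)|s|_1$. So both cones are pointed.

In the first case, a rational change of coordinates lets us assume $S=S_e\subset\mathbb N^d$. Use the map $y\mapsto(y,(\sum y_i)(1,e,e^2))$. The linear form $(0,e^2,-2e,1)$ vanishes on its image, and takes the value $(e-e')^2|s|_1$ on a generator of index $e'$. So only generators of index $e$ contribute to the section.

In the second case write $S=S_e$ and choose a rational $\lambda\ge|\cdot|_\infty$ on $S^\vee$. Use the map $y\mapsto(y,\lambda(y)(e^2,-2e,1))$. The section is defined by the inequalities $s\cdot y+(e-e')^2|s|_1\lambda(y)\ge0$ for $s\in S_{e'}$. Those with $e'=e$ define $S^\vee$, and they imply the others. ∎

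## 3. The Keel–Vermeire divisors

Label the marked points on $\overline M_{0,6}$ by $a,a',b,b',c,c'$. The Keel–Vermeire divisor $KV$ is the closure of the locus of smooth curves on which $c'=\sigma_{aa',bb'}(c)$.

**Lemma 3.1.** *There is a curve class $\zeta$ on $\overline M_{0,6}$ with $\zeta\cdot KV=0$, such that for every other prime divisor $D$ the number $\zeta\cdot D$ is at least the degree of the map $D\to\overline M_{0,5}$ that forgets $c'$.*

**Proof.** Normalize $c=0$ and $c'=\infty$. By [Ka], $\overline M_{0,6}$ is obtained from $\mathbb P^3$, with coordinates $[a:a':b:b']$, by blowing up the four coordinate points and $p=[1:1:1:1]$, and then the ten lines joining these points. The divisor $KV$ is the strict transform of the smooth quadric $aa'=bb'$. This quadric contains the five points and exactly four of the lines, none of the four passing through $p$.

Let $\Gamma$ be the strict transform of a general conic through $p$ on the quadric. Then $KV\cdot\Gamma=4-1-4=-1$. These curves cover a dense subset of $KV$, so $D\cdot\Gamma\ge0$ for $D\ne KV$. A fiber of the forgetful map meets $KV$ once. Take for $\zeta$ the sum of $\Gamma$ and this fiber. ∎

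We give $N_2((\mathbb P^1)^r)$ the norm $\|\gamma\|=\max_{i,l}|h_ih_l\cdot\gamma|$, where the $h_i$ are the point classes of the factors.

**Proposition 3.2.** *Let $W$ be a variety and $x:W\to(\mathbb P^1)^r$ a morphism. There are an integer $n$, a morphism $\mathbf x:\overline M_{0,n}\to(\mathbb P^1)^r$, a rational map $\mu:W\dashrightarrow\overline M_{0,n}$ with $\mathbf x\mu=x$, and a rational class $\mathfrak p\in\operatorname{Nef}^2(\overline M_{0,n})$, such that:*

1. *$\mathfrak p\cdot\Sigma=0$ for every surface $\Sigma$ in the closure of the image of $\mu$;*
2. *for every surface $\Sigma\subset\overline M_{0,n}$, either $\mathbf x_*[\Sigma]\in x_*\operatorname{Eff}_2(W)$ or $\|\mathbf x_*[\Sigma]\|\le\mathfrak p\cdot\Sigma$.*

**Proof.** The field $K=\overline{\mathbb Q}(W)$ is countable, and the components $x_1,\dots,x_r$ of $x$ are points of $\mathbb P^1(K)$. Let $T\subset\mathbb P^1(K)$ be a finite set containing them together with $0,1,\infty$. It defines a rational map $\mu:W\dashrightarrow\overline M_{0,T}$.

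For $p\in T$, let $\mathbf x_p:\overline M_{0,T}\to\mathbb P^1$ be the cross-ratio of the mark $p$ with respect to the marks $0,1,\infty$. It records the position of $p$ after the curve is contracted onto the component that separates those three marks. Put $\mathbf x=(\mathbf x_{x_1},\dots,\mathbf x_{x_r})$. For $Q\subset T$, let $\pi_Q$ be the forgetful map to $\overline M_{0,Q}$. Define
$$\mathfrak p_T=\sum_Q\pi_Q^*[\mathrm{pt}]+\sum_{Q'}\pi_{Q'}^*\zeta .$$
Here $Q$ runs over the five-element subsets for which $\pi_Q\mu$ is not dominant, and $Q'$ runs over the sextuples $(a,a',b,b',c,c')$ of distinct elements with $c'=\sigma_{aa',bb'}(c)$. By Lemma 3.1, each summand is nef and satisfies assertion 1.

Let $\Sigma\subset\overline M_{0,T}$ be a surface. Define $f:T\to\mathbb P^1(\mathbb C(\Sigma))$ by $f(p)=\mathbf x_p|_\Sigma$. By the *degree* of five points of $\mathbb P^1(\mathbb C(\Sigma))$ we mean the degree of the induced map $\Sigma\dashrightarrow M_{0,5}$. We take it to be $0$ if the points are not distinct or the map is not dominant.

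**Claim.** *Let $a,a',b,b',c\in T$ have images of degree $\delta>\mathfrak p_T\cdot\Sigma$, and suppose that $c'=\sigma_{aa',bb'}(c)$ lies in $T$. Then (1) holds.*

Let $Q$ be the set of these five points. Their images are distinct, so $\pi_Q^*[\mathrm{pt}]\cdot\Sigma=\delta$. Hence $Q$ does not occur in $\mathfrak p_T$; that is, $\pi_Q\mu$ is dominant. In particular $c$ is not a fixed point of the involution, so $Q'=(a,a',b,b',c,c')$ does occur in $\mathfrak p_T$. The image $\pi_{Q'}(\Sigma)$ is a prime divisor. If it were different from $KV$, Lemma 3.1 would give $\pi_{Q'}^*\zeta\cdot\Sigma\ge\delta$. So it is $KV$, and its generic point is a smooth curve. This curve is the component on which the five points are distinct, marked by $f(Q')$. The Claim follows.

Let $Z\subset(\mathbb P^1)^r$ be the union of the Galois conjugates of $x(W)$. It is defined by finitely many integral multihomogeneous polynomials that vanish at $(x_1,\dots,x_r)$. We now show that there are a set $T$ and an integer $C$ such that
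$$\|\mathbf x_*[\Sigma]\|\le C\,\mathfrak p_T\cdot\Sigma\qquad\text{whenever }\mathbf x(\Sigma)\not\subset Z.\tag{4}$$

Suppose not, and exhaust $\mathbb P^1(K)$ by sets $T_1\subset T_2\subset\cdots$. For each $j$ there is a surface $\Sigma_j\subset\overline M_{0,T_j}$ with $\mathbf x(\Sigma_j)\not\subset Z$ and
$$\nu_j:=\|\mathbf x_*[\Sigma_j]\|>j\,\mathfrak p_{T_j}\cdot\Sigma_j .$$
Fix a nonprincipal ultrafilter, and let $L$ be the ultraproduct of the fields $\mathbb C(\Sigma_j)$. The maps $f$ attached to the $\Sigma_j$ define a map $f:\mathbb P^1(K)\to\mathbb P^1(L)$. Call a quintuple in $\mathbb P^1(L)$ free if the degrees $\delta_j$ of its representatives satisfy $\lim\delta_j/\nu_j\in(0,\infty]$ along the ultrafilter.

Property (F1) is clear. For $g,h\in\mathbb C(\Sigma_j)^*$, the degree of $(0,\infty,1,g,h)$ is the degree of $h$ on a general fiber of $g$. This is subadditive under multiplication in $h$ and unchanged by inversion, which gives (F2). The map $(g,h)\mapsto(\infty,1,g,h,gh)\in M_{0,5}$ is birational, since
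$$g=\frac{gh-g}{h-1},\qquad h=\frac{gh-h}{g-1}$$
are ratios of differences of the four finite points. This gives (F3).

By the definition of $\nu_j$, two of the $f(x_i)$ are independent. By the Claim, (1) holds for every quintuple with free image. Lemma 2.1 therefore shows that $\mathbf x(\Sigma_j)\subset Z$ for almost all $j$. This contradiction proves (4).

Put $\mathfrak p=C\mathfrak p_T$. It remains to treat the case $\mathbf x(\Sigma)\subset Z$. Automorphisms of $\mathbb C$ preserve classes in $(\mathbb P^1)^r$. So a surface in $Z$ has the class of a surface in $x(W)$, and the latter is the image of a surface in $W$. Hence $\mathbf x_*[\Sigma]\in x_*\operatorname{Eff}_2(W)$. ∎

## 4. The cones of an arbitrary variety

Call a morphism of varieties *admissible* if it is a composition of finite surjective morphisms and of blow-ups with smooth connected centers, all intermediate varieties being smooth.

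**Lemma 4.1.** *If $\rho:X'\to X$ is admissible, there is a rational linear map $s:N_2(X)\to N_2(X')$ with $\rho_*s=\mathrm{id}$ and $s(\operatorname{Eff}_2(X))\subset\operatorname{Eff}_2(X')$.*

**Proof.** It suffices to treat one step. If $\rho$ is finite it is flat, and we take $s=\rho^*/\deg\rho$.

Let $\rho$ be the blow-up of a center $B$ of codimension $c\ge2$, with exceptional divisor $p:G\to B$. Choose $H$ ample on $X$ so that $A=\rho^*H-G$ is very ample. By the blow-up formula [F, §6.7], the kernel of $\rho_*$ is spanned by the effective classes $A^i\cap[p^{-1}(V)]$ with $V\subset B$ and $i<c-1$. Let $J$ be the sum of finitely many of them that span the kernel. There is a constant $C_0$ such that $C_0\|\kappa\|J-\kappa$ is effective for every $\kappa\in\ker\rho_*$.

Every surface $\Sigma\subset X$ has an effective lift $\Sigma'$ with $A^2\cdot\Sigma'=O(H^2\cdot\Sigma)$. If $\Sigma\not\subset B$, take the strict transform, on which $\rho^*H^2-A^2=G(\rho^*H+A)$ is nonnegative. If $\Sigma\subset B$, take $A^{c-1}\cap[p^{-1}(\Sigma)]$, whose degree is the value on $\Sigma$ of the fixed class $p_*(A^{c+1})\in N^2(B)$.

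Thus $\Sigma'-\rho^*\Sigma$ lies in $\ker\rho_*$ and has norm $O(H^2\cdot\Sigma)$. For a large integer $C$, the map $s(\gamma)=\rho^*\gamma+C(H^2\cdot\gamma)J$ has the required properties. ∎

**Lemma 4.2.** *For every variety $X$ there are an admissible morphism $\rho:W\to X$ and a morphism $x:W\to(\mathbb P^1)^r$ with $\rho^*N^2(X)\subset x^*N^2((\mathbb P^1)^r)$.*

**Proof.** The space $N^2(X)$ is spanned by the classes $\mathrm{ch}_2$ of finitely many vector bundles. Resolve rational sections of their flag bundles by smooth blow-ups $X_1\to X$. On $X_1$ these classes become polynomials in very ample divisors, which define a morphism $X_1\to\prod\mathbb P^{m_i}$.

Pull back a general translate of the finite flat map
$$\prod(\mathbb P^1)^{m_i}\to\prod\operatorname{Sym}^{m_i}\mathbb P^1=\prod\mathbb P^{m_i}.$$
The fiber product is smooth by Kleiman's transversality theorem [Kl]. Let $W$ be one of its components. ∎

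Given $X$, choose $W$ as in Lemma 4.2. By duality there is a rational linear map $q$ with $qx_*=\rho_*$. Apply Proposition 3.2, and blow up $W$ further along smooth centers so that $\mu$ becomes a morphism. This does not change $x_*\operatorname{Eff}_2(W)$. Let $s$ be given by Lemma 4.1, and put
$$\varphi=\mu_*s:N_2(X)\to N_2(\overline M_{0,n}),\qquad \Pi=q\,\mathbf x_*:N_2(\overline M_{0,n})\to N_2(X).$$
Then $\Pi\varphi=\mathrm{id}$, the map $\varphi$ preserves effectivity, and $\mathfrak p$ vanishes on the image of $\varphi$. Fix a norm on $N_2(X)$. After replacing $\mathfrak p$ by a multiple, every surface $\Sigma\subset\overline M_{0,n}$ satisfies
$$\Pi[\Sigma]\in\operatorname{Eff}_2(X)\qquad\text{or}\qquad\|\Pi[\Sigma]\|\le\mathfrak p\cdot\Sigma.\tag{5}$$

**Proposition 4.3.** *For every variety $X$ there is an $n$ such that $\operatorname{Eff}_2(X)$, $\overline{\operatorname{Eff}}_2(X)$ and $\operatorname{Nef}^2(X)$ are sections of the corresponding cones of $\overline M_{0,n}$.*

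**Proof.** Let $\eta$ be an effective class on $\overline M_{0,n}$. By (5), $\Pi\eta$ is the sum of an effective class and a class of norm at most $\mathfrak p\cdot\eta$. Taking $\eta=\varphi(\gamma)$, we see that $\gamma$ is effective if $\varphi(\gamma)$ is. Letting $\eta$ tend to $\varphi(\gamma)$ gives the same for the closed cones.

Choose a rational linear form $\lambda$ that dominates the dual norm on $\operatorname{Nef}^2(X)$, and consider
$$\alpha\longmapsto\Pi^*\alpha+\lambda(\alpha)\mathfrak p .$$
By (5), this map sends nef classes to nef classes. The image of $\alpha$ takes the value $\alpha\cdot\gamma$ on $\varphi(\gamma)$. So the map is injective, and $\alpha$ is nef whenever its image is. ∎

## 5. The effective cone

Fix an elliptic curve $E$ over $\mathbb Q$. By the theorem of the cube, there is a linear map $\mathcal Q_I\to N^1(E^I)$ sending the square of an integral linear form $l$ to the pullback of the origin under $l:E^I\to E$. We use the same symbol for a quadratic form and for its class. The class $|w|^2$ is ample.

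For a primitive vector $v\in\mathbb Z^I$, the elliptic curve $E_v=\{(v_ie)_{i\in I}:e\in E\}$ satisfies $q\cdot E_v=q(v)$. An arbitrary curve $C\subset E^I$ is nonnegative on squares. So there are finitely many nonzero real vectors $w^{(1)},w^{(2)},\dots$ with
$$q\cdot C=\sum_a q(w^{(a)})\qquad\text{for all }q\in\mathcal Q_I.\tag{6}$$

The following lemma lets us discard unwanted coordinates of a cycle class.

**Lemma 5.1.** *Let $Y$ be a variety with an ample divisor $H$, and let $\alpha_1,\dots,\alpha_m\in N^2(Y)$ be rational polynomials in divisors. There is a closed embedding $i:Y\to X$ into a variety such that:*

1. *the kernel of $i_*:N_2(Y)\to N_2(X)$ is the annihilator of $H^2,\alpha_1,\dots,\alpha_m$;*
2. *$\operatorname{Eff}_2(X)\cap i_*N_2(Y)=i_*\operatorname{Eff}_2(Y)$.*

**Proof.** The $K$-theory class $(1-\mathcal O(D))(1-\mathcal O(D'))$ has rank $0$, $c_1=0$ and $\mathrm{ch}_2=DD'$. So a positive multiple of $\alpha_j$ equals $\mathrm{ch}_2(\xi)$ for a class $\xi=[V_1]-[V_2]$ with rank $0$ and $c_1=0$. Embedding $V_2$ as a subbundle of some $\mathcal O(aH)^{\oplus b}$, we may write $\xi=[V]-b[\mathcal O(aH)]$. A twist of $V$ by a multiple of $H$ is globally generated, and so defines a map to a Grassmannian.

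In this way we embed $Y$ in a product $P$ of a projective space and Grassmannians, such that the image of $H^4(P,\mathbb Q)$ in $N^2(Y)$ has the same span as $H^2,\alpha_1,\dots,\alpha_m$.

Let $y=\dim Y$, and choose $e\ge\max(2y,5)$ and $h>2e$. Regard $Y$ as $Y\times\{o\}$ inside $P'=P\times\mathbb P^h$. Let $X\subset P'$ be the intersection of $c=\dim P'-e$ general, sufficiently ample hypersurfaces containing $Y$.

By Bertini's theorem $X$ is smooth away from $Y$. Along $Y$, the differentials of the equations are general sections of the twisted conormal bundle, which is globally generated. They are dependent in codimension $e-y+1>y$, hence nowhere. So $X$ is smooth.

The pairs of distinct points of $P'\setminus Y$ with the same image in $\mathbb P^h$ form a family of dimension $2\dim P'-h<2c$. Each pair imposes $2c$ independent conditions on the equations. So $X\setminus Y\to\mathbb P^h$ is injective.

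By the Lefschetz theorem for zero loci of ample bundles [L, Theorem 7.1.1], restriction $H^j(P',\mathbb Q)\to H^j(X,\mathbb Q)$ is an isomorphism for $j<e$. Thus $X$ is connected and the first assertion holds. An effective cycle with class in $i_*N_2(Y)$ is killed by the hyperplane class of $\mathbb P^h$. Its components are therefore contracted to points of $\mathbb P^h$, so they lie in $Y$. ∎

Now let $S\subset\mathbb N^d\setminus\{0\}$ be an r.e. set spanning $\mathbb R^d$. Take $q_1,\dots,q_t\in\mathcal Q_I$ and $\ell$ from Lemma 2.2, and consider
$$\boxed{\,Y:=E^I\times\operatorname{Bl}_0E^I\,}$$
Write $w$ and $w'$ for the variables on the two factors, and $G$ for the exceptional divisor. Set
$$\tau=(w_0')^2-G,\qquad H_1=|w|^2,\qquad H_2=M|w'|^2+\tau,$$
where the integer $M$ is so large that $H_2$ is ample on the second factor. Put $H=H_1+H_2$. Denoting by $q_l(w,w')$ the polarization of $q_l$, define three classes in $N^2(Y)$:
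$$\alpha_1=H_1^2+H_2^2,\qquad \alpha_2=\sum_{i<j}(w_iw'_j-w_jw'_i)^2+\sum_l q_l(w,w')^2,\qquad \alpha_3=H_1\tau .$$
Here $\alpha_2$ is read as an element of $\mathcal Q_I\otimes\mathcal Q_I$. Let $\Sigma_v$ be the product of $E_v$ with the strict transform of $E_v$.

**Claim 5.2.** *The effective classes annihilated by $\alpha_1,\alpha_2,\alpha_3$ form the cone generated by the $[\Sigma_v]$, where $v$ runs over the integer common zeros of the $q_l$ with $v_0=1$.*

**Proof.** These surfaces are annihilated by the three classes. Conversely, take an effective cycle annihilated by them. Since $\alpha_1$ vanishes on it, each of its components is a product of curves $C\times C'$.

By (6), $\alpha_2$ is nonnegative on products, so it vanishes on each component. Suppose $C'\not\subset G$. Then all the vectors attached by (6) to $C$ and to the image of $C'$ are proportional to a single common zero $v$ of the $q_l$. Intersection numbers are rational, so we may take $v$ integral and primitive. The homomorphisms $v_jw_i-v_iw_j$ have degree zero on both curves. Hence both curves are translates of $E_v$.

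By Lemma 2.2 we have $v_0\ne0$. So $\tau\cdot C'=v_0^2-G\cdot C'\ge0$, with equality exactly when $v_0=\pm1$ and $C'$ is the strict transform of $E_v$ itself. If instead $C'\subset G$, then $\tau\cdot C'>0$. Thus $\alpha_3$ is nonnegative on each component, and its vanishing gives the Claim. ∎

For $1\le j\le d$ put $o_j=(w_j\,\ell(w))\cdot H_2\in N^2(Y)$. For $v$ as in the Claim,
$$o_j\cdot\Sigma_v=M|v|^2\,\ell(v)\,v_j,\qquad H^2\cdot\Sigma_v=2M|v|^4=62\sum_j o_j\cdot\Sigma_v .$$
Apply Lemma 5.1 to $\alpha_1,\alpha_2,\alpha_3,o_1,\dots,o_d$, and let $\Lambda\subset N_2(X)$ be the span of the classes $i_*[\Sigma_v]$.

By the two formulas and the first assertion of that lemma, $(o_1,\dots,o_d)$ defines an isomorphism $\Lambda\to\mathbb R^d$. By its second assertion and Claim 5.2, the cone $\Lambda\cap\operatorname{Eff}_2(X)$ is generated by the $i_*[\Sigma_v]$. By Lemma 2.2, this cone corresponds to $\operatorname{cone}(S)$. Any pointed cone can be moved into the positive orthant by a rational change of coordinates, so we have proved:

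**Proposition 5.3.** *If $S\subset\mathbb Z^d$ is r.e., spans $\mathbb R^d$ and generates a pointed cone, then $\operatorname{cone}(S)$ is a section of $\operatorname{Eff}_2(X)$ for some variety $X$.* ∎

## 6. The nef cone

Nefness requires an estimate on all surfaces of a product, and not only on products of curves.

**Lemma 6.1.** *Let $X_1,X_2$ be varieties with ample classes $H_1,H_2$, and fix a norm on $N^1(X_1)\otimes N^1(X_2)$. There is a constant $C$ with the following property. If $F\in N^1(X_1)\otimes N^1(X_2)$ is nonnegative on all products of curves, then $F+C\|F\|(H_1^2+H_2^2)$ is nef on $X_1\times X_2$.*

**Proof.** On $N^1(X_i)$ use the norm $\|a\|=\min\{t:tH_i\pm a\text{ are nef}\}$. Let $\Sigma$ be a surface, and compute all products on a resolution of $\Sigma$. For $a\in N^1(X_i)$ and $a'\in N^1(X_j)$ we then have $|aa'|\le\|a\|\|a'\|H_iH_j$. Put $\delta=H_1^2+H_2^2$ and $m=H_1H_2$. If $m=0$ then $F\cdot\Sigma=0$, so assume $m>0$.

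For $a\in N^1(X_1)$ and $b\in N^1(X_2)$ set
$$a_0=a-\frac{aH_2}{m}H_1,\qquad b_0=b-\frac{bH_1}{m}H_2 .$$
Then $\|a_0\|\le2\|a\|$, $\|b_0\|\le2\|b\|$, and $a_0H_2=b_0H_1=0$.

Let $A=H_1+H_2$, so that $A^2>\delta$. By the Hodge index theorem, $Q(z)=2(zA)^2/A^2-z^2$ is positive definite, and $(zz')^2\le Q(z)Q(z')$. Both $|a_0A|/\|a_0\|$ and $|a_0^2|/\|a_0\|^2$ are at most $\delta$ when $a_0\neq0$. So $Q(a_0)\le3\|a_0\|^2\delta$, and similarly for $b_0$. Therefore
$$\Big|\,ab-\frac{(aH_2)(bH_1)}{m}\Big|=|a_0b_0|\le12\,\|a\|\,\|b\|\,\delta .$$
The functional $a\otimes b\mapsto(aH_2)(bH_1)/m$ is evaluation on a product of effective curve classes, so it is nonnegative on $F$. Expanding $F$ in a fixed basis gives $F\cdot\Sigma\ge-C\|F\|\delta$. ∎

**Lemma 6.2.** *For each $N$ there are a variety $X_N$ and a rational linear map $D:\mathcal P_N\to N^1(X_N)$ such that:*

1. *$D(p)$ is nef whenever $p\ge0$ on $\mathbb Z^N$;*
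2. *for every $b\in\mathbb Z^N$ there is a curve $C_b$ with $D(p)\cdot C_b=p(b)$ for all $p$.*

**Proof.** Let $z_0,\dots,z_N$ be the coordinates of $E^{N+1}$. Let $X_N\to E^{N+1}$ resolve the maps $(z_0,z_j):E^{N+1}\dashrightarrow\operatorname{Bl}_0E^2$, and be an isomorphism over $\{z_0\ne0\}$. Let $G_j$ be the pullback of the exceptional curve $G$ under the $j$-th map. Define
$$D(1)=z_0^2,\qquad D(b_j)=z_0z_j,\qquad D(b_j^2)=z_j^2+z_0^2-G_j .$$
The strict transform $C_b$ of $E_{(1,b)}$ has $G_j\cdot C_b=1$. This gives the second assertion.

If $p\ge0$ on $\mathbb Z^N$, then $p$ is a sum of polynomials in one variable, each nonnegative on $\mathbb Z$. Such a polynomial of degree at most $2$ is a nonnegative combination of $1$ and the polynomials $p_m=(b_j-m)(b_j-m-1)$, $m\in\mathbb Z$. Indeed, if it is not constant, choose an integer $m$ within $1/2$ of its vertex. Then it is a nonnegative combination of $p_{m-1}$ and $p_m$, plus its value at $m$.

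The class $D(1)$ is nef. With $u=z_j-mz_0$ and $v=z_j-(m+1)z_0$, the class $D(p_m)$ is the pullback from $\operatorname{Bl}_0E^2$ of
$$uv+(u-v)^2-G=\tfrac12(C_1+C_2+C_3+G).$$
Here the $C_i$ are the strict transforms of $u=0$, $v=0$ and $u=v$. They are disjoint, have self-intersection $-1$, and meet $G$ once. So this effective divisor has degree $0$ on each $C_i$ and degree $1$ on $G$. It is therefore nef. ∎

Let $S\subset\mathbb Z^d$ be r.e. with $S^\vee$ pointed. Take $F_y$ from Lemma 2.3 and consider
$$\boxed{\,X:=E^I\times X_N\,}$$
By Lemma 6.2, $F_y$ defines a class in $N^1(E^I)\otimes N^1(X_N)$. For $y\in S^\vee$ this class is nonnegative on all products of curves, by (6) and the first assertions of Lemmas 2.3 and 6.2. With $C$ as in Lemma 6.1, choose a rational linear form $\lambda'$ such that $\lambda'(y)\ge C\|F_y\|$ on $S^\vee$. Then
$$\alpha(y)=F_y+\lambda'(y)(H_1^2+H_2^2)$$
is nef for all $y\in S^\vee$.

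Conversely, for each $s\in S$ the second assertions of these lemmas give a surface $E_v\times C_b$ on which $\alpha(y)$ takes the value $s\cdot y$. So if $\alpha(y)$ is nef, then $y\in S^\vee$. The map $\alpha$ is injective because $S^\vee$ contains no line. Hence:

**Proposition 6.3.** *If $S\subset\mathbb Z^d$ is r.e. and $S^\vee$ is pointed, then $S^\vee$ is a section of $\operatorname{Nef}^2(X)$ for some variety $X$.* ∎

## 7. The cones of $\overline M_{0,n}$

The constraint that holds on every variety is the following.

**Lemma 7.1.** *Let $X$ be a smooth projective variety over any algebraically closed field. In a rational basis of $N_j(X)$, the cone $\operatorname{Eff}_j(X)$ is generated by an r.e. set of integer vectors, and so is each of its sections. The cone $\operatorname{Nef}^j(X)$ and each of its sections have the form $S^\vee$ with $S$ r.e. All these cones are pointed.*

**Proof.** The variety is defined over the algebraic closure $k_0$ of a finitely generated field, and $k_0$ is a computable field. Every component of the Hilbert scheme has a $k_0$-point, so it suffices to use subschemes defined over $k_0$. These can be listed by their equations, and their intersection numbers with a fixed basis of $N^j(X)$ can be computed (see [PTL]). This gives an r.e. set of generators for $\operatorname{Eff}_j(X)$, and with it the statements on nef cones.

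A section of $\operatorname{Eff}_j(X)$ is a union of rational polyhedral cones, so it is generated by its integer points. These can be listed by running through the rational combinations of the generators. Finally, $\operatorname{Eff}_j(X)$ is pointed by [FL], and its dual is pointed because effective classes span $N_j(X)$. ∎

We can now put the steps together.

**Theorem 7.2.** *For every $d\ge1$ there is an integer $n_0(d)$ with the following property. Let $k\ge2$ and $n\ge n_0(d)+k$, and let $\mathcal C\subset\mathbb R^d$ be a convex cone.*

*(a) $\mathcal C$ is a section of $\operatorname{Eff}_k(\overline M_{0,n})$ if and only if it is pointed and generated by a recursively enumerable set of integer vectors.*

*(b) $\mathcal C$ is a section of $\operatorname{Nef}^k(\overline M_{0,n})$ if and only if it is pointed and defined by a recursively enumerable set of inequalities $s\cdot y\ge0$ with $s\in\mathbb Z^d$.*

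**Proof.** The conditions are necessary by Lemma 7.1.

Let $\pi:\overline M_{0,n+1}\to\overline M_{0,n}$ be the universal curve, and let $A$ be an ample divisor of degree $\delta$ on its fibers. Pushforward along one of the marked points exhibits $\operatorname{Eff}_k(\overline M_{0,n})$ as a section of $\operatorname{Eff}_k(\overline M_{0,n+1})$. The map $\pi^*$ does the same for $\operatorname{Nef}^k$.

Moreover $\pi$ is flat, and $\pi_*(A\cdot\pi^*\gamma)=\delta\gamma$. So the maps $\gamma\mapsto\pi^*\gamma$ and $\alpha\mapsto A\cdot\pi^*\alpha$ exhibit $\operatorname{Eff}_k$ and $\operatorname{Nef}^k$ of $\overline M_{0,n}$ as sections of $\operatorname{Eff}_{k+1}$ and $\operatorname{Nef}^{k+1}$ of $\overline M_{0,n+1}$.

It therefore suffices to find, for $k=2$, one value of $n$ that works for (a) and one that works for (b). Let $\mathcal U$ be the set of Lemma 2.4. By Propositions 5.3 and 4.3, $\operatorname{cone}(\mathcal U)$ is a section of some $\operatorname{Eff}_2(\overline M_{0,n})$. By Propositions 6.3 and 4.3, $\mathcal U^\vee$ is a section of some $\operatorname{Nef}^2(\overline M_{0,n})$. Lemma 2.4 completes the proof. ∎

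**Corollary 7.3.** *Fix $k\ge2$.*

1. *For each sufficiently large $n$, no algorithm decides whether a class in $A_k(\overline M_{0,n})$ has an effective multiple, and no algorithm decides whether a class in $A^k(\overline M_{0,n})$ is nef.*
2. *Let $X$ be a smooth projective variety over any algebraically closed field, and let $j$ be arbitrary. For all large $n$, the cone $\operatorname{Eff}_j(X)$ is a section of $\operatorname{Eff}_k(\overline M_{0,n})$, and $\operatorname{Nef}^j(X)$ is a section of $\operatorname{Nef}^k(\overline M_{0,n})$.*

**Proof.** Rational and numerical equivalence agree on $\overline M_{0,n}$ [Ke]. Let $R\subset\mathbb N$ be r.e. but not recursive, and put $S=\{(1,e,e^2):e\in R\}$. Both $\operatorname{cone}(S)$ and $S^\vee$ are pointed. The vector $(1,e,e^2)$ lies in $\operatorname{cone}(S)$ exactly when $e\in R$. The vector $(2e^2-1,-4e,2)$ lies in $S^\vee$ exactly when $e\notin R$. So Theorem 7.2 gives the first assertion. The second follows from Theorem 7.2 and Lemma 7.1. ∎

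**Remark 7.4.** The ultraproduct in Proposition 3.2 gives no explicit value of $n_0(d)$. The argument needs quintuples of marked points with two moduli, so it does not apply to curves. It also says nothing about the cone of effective divisors of $\overline M_{0,n}$ itself, since the codimension of our cycles is large.

## References

[A] V. Alexeev, *The F-conjecture is false*, arXiv:2612.44920.

[B] L. Braun, *The moduli space of stable rational curves with seven marked points is not a Mori Dream Space*, arXiv:2611.41144.

[BS] Y. Bae, J. Schmitt, *Chow rings of stacks of prestable curves II*, J. Reine Angew. Math. 800 (2023).

[CC] D. Chen, I. Coskun, *Extremal higher codimension cycles on moduli spaces of curves*, Proc. London Math. Soc. 111 (2015).

[CLTU] A.-M. Castravet, A. Laface, J. Tevelev, L. Ugaglia, *Blown-up toric surfaces with non-polyhedral effective cone*, arXiv:2009.14298.

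[D] M. Davis, *Hilbert's tenth problem is unsolvable*, Amer. Math. Monthly 80 (1973).

[DELV] O. Debarre, L. Ein, R. Lazarsfeld, C. Voisin, *Pseudoeffective and nef classes on abelian varieties*, Compositio Math. 147 (2011).

[F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[FL] M. Fulger, B. Lehmann, *Positive cones of dual cycle classes*, Algebraic Geometry 4 (2017).

[Fu] D. Fulghesu, *The Chow ring of the stack of rational curves with at most 3 nodes*, arXiv preprint, 2009.

[Ka] M. Kapranov, *Chow quotients of Grassmannians I*, Adv. Soviet Math. 16 (1993).

[Ke] S. Keel, *Intersection theory of moduli space of stable n-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992).

[Kl] S. Kleiman, *The transversality of a general translate*, Compositio Math. 28 (1974).

[KM] S. Keel, J. McKernan, *Contractible extremal rays on $\overline M_{0,n}$*, arXiv:alg-geom/9607009.

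[L] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.

[Mu] S. Mullane, *Isoresidual fibrations and the birational geometry of moduli of pointed stable curves*, arXiv:2510.25044.

[PTL] B. Poonen, D. Testa, R. van Luijk, *Computing Néron–Severi groups and cycle class groups*, Compositio Math. 151 (2015).

[S] L. Schaffler, *On the cone of effective 2-cycles on $\overline M_{0,7}$*, Eur. J. Math. 1 (2015).

[Va] R. Vakil, *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math. 164 (2006).

[Ve] P. Vermeire, *A counterexample to Fulton's conjecture on $\overline M_{0,n}$*, J. Algebra 248 (2002).
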